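\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}{Example}

\newcommand{\ep}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ov}{\overline}

\title{Noise Selects One of Infinitely Many Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a continuous map of a closed surface, perturbed at each iteration by small Gaussian noise. We prove that the stationary measures satisfy a large deviation principle whose rate function depends continuously on $f$. No finiteness of the number of attractors is assumed. Moreover, for a generic $C^r$ diffeomorphism, $1\le r\le\infty$, the stationary measures concentrate exponentially fast on a single quasi-attractor. This holds in particular in the Newhouse domains, where infinitely many sinks coexist. The same results hold in any dimension for noise with sufficiently light tails.
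\end{abstract}

\section{Introduction}

Let $f:M\to M$ be a diffeomorphism of a closed manifold and consider the random orbits
\[
x_{n+1}=f(x_n)+\text{Gaussian noise with variance of order }\ep .
\]
These orbits move from one attractor to another, and their time averages are given by a single stationary measure $\mu_\ep$. If $f$ has infinitely many attractors, which of them carry the mass of $\mu_\ep$ when $\ep\to0$? Does the noise choose just one when $f$ is typical?

The use of vanishing noise to select an invariant measure is a proposal attributed to Kolmogorov, see~\cite{ER}. Related ideas underlie Ruelle's definition of attractors~\cite{Ru} and Zeeman's notion of stability~\cite{Ze}. Freidlin and Wentzell~\cite[Chapter 6]{FW} computed the exponential asymptotics of $\mu_\ep$ for flows, and Kifer~\cite{Ki1,Ki2} developed the theory for maps. They assume that the recurrent dynamics splits into \emph{finitely many} classes. The answer is a minimum over trees having these classes as vertices.

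This assumption is not generic. Newhouse~\cite{N1,N2} found open sets of $C^r$ surface diffeomorphisms, $r\ge2$, whose generic element has infinitely many sinks; see~\cite[Section 1.4]{MT} for later results of this kind. Grouping the classes into finitely many small sets does not directly reduce the problem to the finite case. Each edge of a tree then carries an error, and the number of edges grows as the sets shrink.

For \emph{bounded} noise, Ara\'ujo~\cite{Ar} treated infinitely many stochastically stable attractors whose basins cover almost every point. Such noise makes no selection: when it is small, each attractor keeps a stationary measure of its own. As far as we know, the questions above were open for Gaussian noise in the Newhouse domains.

We answer them on surfaces. We show (Theorem~\ref{thmA}) that for \emph{every} continuous map the density of $\mu_\ep$ is $\exp(-(V_f+o(1))/\ep)$, where $V_f$ depends continuously on $f$ and its zero set is a union of quasi-attractors. Our main result (Theorem~\ref{thmB}) says that for a generic diffeomorphism, in \emph{every} $C^r$ topology, this zero set is a single quasi-attractor. In dimension $d$ both results hold for noise with tails $\exp(-|z|^\beta/\ep)$, where $\beta\ge d$ and $\beta>1$.

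We use no formula for $V_f$. Instead we characterize it by the equality of the probability fluxes in the two directions between complementary sets of recurrent points. For finite graphs these are the max-balancing equations of Schneider and Schneider~\cite{SS}, which Puhalskii~\cite{Pu} used to identify rate functions in the finite case. Infinitely many attractors are controlled by a volume count. As in~\cite{Ar}, the point is that noise of a given size spreads every attractor over a ball of definite radius. Here the count takes the form of a Sard type lemma of Ferry~\cite{Fe}, as applied to Aubry sets by Fathi, Figalli and Rifford~\cite{FFR}.

To break a tie between attractors we make it harder to leave one group of them. The difficulty is that a small perturbation may change infinitely many transition rates at once, and we have no bound on the sum of these changes. We construct a smooth perturbation for which the required comparisons of fluxes hold with no error term. No closing or connecting lemma is involved, which is why all values of $r$ are allowed.

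Our results leave two questions open.

\medskip
\noindent{\bf Problem:} \emph{Does Gaussian noise select a single quasi-attractor for generic diffeomorphisms in dimension three or more?}

\medskip
\noindent{\bf Problem:} \emph{For a generic surface diffeomorphism, does $\mu_\ep$ converge also when the selected quasi-attractor carries many invariant measures?}

\medskip
Section~\ref{statement} contains the definitions, the statements and two examples. Theorem~\ref{thmA} is proved in Section~\ref{cost} and Theorem~\ref{thmB} in Section~\ref{selection}.

\section{Statement of the results}
\label{statement}

\subsection{Random perturbations with unbounded noise}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, with normalized volume $m$. We fix an exponent $\beta$ with
\[
\beta\ge d\qquad\text{and}\qquad\beta>1 .
\]
For a continuous map $f:M\to M$ we put
\[
c_f(x,y)=\dist(f(x),y)^\beta .
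\]

\begin{definition}
A \emph{random perturbation} of $f$ is a family of positive continuous functions $p_\ep$ on $M\times M$ such that
\begin{enumerate}
\item[I)] $\int p_\ep(x,y)\,dm(y)=1$ for all $x\in M$;
\item[II)] $\ep\log p_\ep\to-c_f$ uniformly when $\ep\to0$.
\end{enumerate}
The parameter $\ep$ may range over any set of positive numbers accumulating at $0$.
\end{definition}

The \emph{standard} example is $e^{-c_f(x,y)/\ep}$ divided by its integral in $y$. Gaussian noise corresponds to $\beta=2$. By Varadhan's formula~\cite{Va} we may then also take the heat kernel at time $\ep/4$ issued from $f(x)$. On a flat torus this amounts to adding a Gaussian vector to $f(x)$.

Since $p_\ep$ is bounded below, the Markov chain with these transition densities has a unique stationary probability measure $\mu_\ep$. Its density $\rho_\ep$ is positive and continuous, and
\begin{equation}\label{stationary}
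\rho_\ep(y)=\int\rho_\ep(x)\,p_\ep(x,y)\,dm(x).
\end{equation}

\subsection{Quasi-attractors}

A \emph{trapping region} is an open set $U$ with $f(\ov U)\subset U$. A \emph{$\delta$-pseudo-orbit} is a sequence $x_0,\dots,x_n$, $n\ge1$, with $\dist(f(x_i),x_{i+1})<\delta$ for all $i<n$.

\begin{definition}
A nonempty compact set $Q$ is a \emph{quasi-attractor} if it is an intersection of trapping regions and, for all $x,y\in Q$ and $\delta>0$, some $\delta$-pseudo-orbit goes from $x$ to $y$.
\end{definition}

Sinks and transitive attractors are quasi-attractors. Distinct quasi-attractors are disjoint, since pseudo-orbits with small jumps cannot leave a trapping region.

\subsection{Selection among infinitely many attractors}

\begin{maintheorem}\label{thmA}
For every continuous map $f:M\to M$ there is a continuous function $V_f:M\to[0,\infty[$ with the following properties.
\begin{enumerate}
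\item For every random perturbation of $f$, the functions $-\ep\log\rho_\ep$ converge uniformly to $V_f$ when $\ep\to0$.
\item The map $f\mapsto V_f$ is continuous for the uniform topologies.
\item The set $Z_f=\{V_f=0\}$ is a nonempty union of quasi-attractors.
\end{enumerate}
\end{maintheorem}

Item 1 gives the large deviation principle: for every Borel set $E$,
\[
-\inf_{\operatorname{int}E}V_f\le\liminf_{\ep\to0}\ep\log\mu_\ep(E)\le\limsup_{\ep\to0}\ep\log\mu_\ep(E)\le-\inf_{\ov E}V_f .
\]

\begin{maintheorem}\label{thmB}
Let $1\le r\le\infty$. For every $f$ in a residual subset of $\Diff^r(M)$, the set $Z_f$ is a single quasi-attractor $Q_f$. Moreover, for each neighborhood $U$ of $Q_f$ there is $\gamma>0$ such that, for every continuous map $g$ uniformly close enough to $f$ and every random perturbation of $g$,
\[
\mu_\ep(M\setminus U)\le e^{-\gamma/\ep}\quad\text{for all small enough }\ep .
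\]
\end{maintheorem}

Condition II implies that $p_\ep(x,\cdot)$ concentrates at $f(x)$, uniformly in $x$. Hence every weak$^*$ accumulation point of $\mu_\ep$ is $f$-invariant. Taking $d=\beta=2$ we obtain the following.

\begin{corollary}
For a generic $C^r$ diffeomorphism $f$ of a closed surface, $1\le r\le\infty$, all zero-noise limits of Gaussian perturbations are supported on one quasi-attractor $Q_f$. If $Q_f$ is uniquely ergodic, then $\mu_\ep$ converges to its invariant measure. If $Q_f$ is a hyperbolic sink, then for all maps $C^1$ close to $f$ the stationary measures converge to the periodic measure on its continuation.
\end{corollary}

\subsection{Examples}

The first example shows that Theorem~\ref{thmB} cannot hold for all maps.

\begin{example}
Let $f$ be a Morse--Smale diffeomorphism with exactly two sinks, exchanged by an isometry that commutes with $f$. The sinks are the only quasi-attractors. The isometry preserves the standard random perturbation, hence also $V_f$. So $Z_f$ consists of both sinks.
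\end{example}

The second lies outside the finite theory.

\begin{example}
Let $r\ge2$ and let $\mathcal N$ be a Newhouse open set of $C^r$ surface diffeomorphisms. A generic $f\in\mathcal N$ has infinitely many sinks and satisfies Theorem~\ref{thmB}. At most one of these sinks meets $Q_f$. Each of the others has a neighborhood whose stationary measure under Gaussian noise is exponentially small, although it retains forever the nearby orbits of a sufficiently small bounded noise.
\end{example}

\section{Cost of randomly perturbed orbits}
\label{cost}

In this section $f$ is any continuous map and $c=c_f$. The notions in the first subsection come from weak KAM theory, see~\cite{FFR,Za}. We prove all that we use.

\subsection{Recurrence at zero cost}

A \emph{path} of length $n\ge1$ is any sequence $x_0,\dots,x_n$ in $M$. The pairs $(x_i,x_{i+1})$ are its \emph{edges}, and its \emph{cost} is $\sum_i c(x_i,x_{i+1})$. Let $S(x,y)=S_f(x,y)$ be the infimum of the costs of the paths from $x$ to $y$. Then $S(x,z)\le S(x,y)+S(y,z)$. Changing the first or the last point of a path shows that $S$ is continuous. The \emph{Aubry set} is the compact set
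\[
\cA=\cA_f=\{a\in M: S(a,a)=0\}.
\]
A \emph{splitting} is an ordered partition $(L,H)$ of $\cA$ into two nonempty compact sets.

A \emph{subsolution} for $f$ is a continuous function $u$ with $u(y)\le u(x)+c(x,y)$ for all $x,y$. It satisfies $u(y)\le u(x)+S(x,y)$ and $u\circ f\le u$. Each function $S(x,\cdot)$ is a subsolution.

\begin{lemma}\label{aubry}
\begin{enumerate}
\item[(a)] The accumulation points of a forward or backward infinite path of finite cost belong to $\cA$. In particular $\omega(x)\subset\cA$, and $S(x,a)=0$ for $a\in\omega(x)$.
\item[(b)] If $a\in\cA$ and $u$ is a subsolution, then $u(y)\le u(a)+\dist(a,y)^\beta$ for all $y\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a$ is an accumulation point, the path has pieces of arbitrarily small cost with both ends arbitrarily close to $a$. So (a) follows from the continuity of $S$.

For (b), take a path from $a$ to $a$ of cost less than $\eta$ and replace its last point by $y$. The new cost is at most $\eta+(\eta^{1/\beta}+\dist(a,y))^\beta$. Now let $\eta\to0$.
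\end{proof}

By (b), the next lemma applies on $A=\cA$ to any subsolution and to the difference of two subsolutions. It is due to Ferry~\cite{Fe}, and it is the only place where we use $\beta\ge d$.

\begin{lemma}\label{sard}
Let $A\subset M$ be compact and let $w:A\to\mathbb R$ satisfy $|w(a)-w(b)|\le2\dist(a,b)^\beta$. Then $w(A)$ has zero Lebesgue measure.
\end{lemma}

\begin{proof}
Let $A'\subset A$ be the set of Lebesgue density points of $A$. The null set $A\setminus A'$ is covered by balls of radii $r_i\le1$ with $\sum r_i^d$ arbitrarily small. The oscillation of $w$ on each ball is at most $2^{\beta+1}r_i^d$. So $w(A\setminus A')$ is null.

Fix an integer $k\ge1$. For $x\in A'$ and small $r\le1$, every point of $B(x,5r)$ is within $r/k$ of $A$. Given $y\in A\cap B(x,5r)$, divide a minimizing geodesic from $x$ to $y$ into $5k$ equal parts, and move each inner division point by at most $r/k$ to a point of $A$. This gives
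\[
|w(y)-w(x)|\le10k\,(3r/k)^\beta\le10\cdot3^\beta k^{1-\beta}r^d .
\]
By the Vitali covering lemma, there are disjoint balls $B(x_i,r_i)$ of this kind such that the balls $B(x_i,5r_i)$ cover $A'$. The sum $\sum r_i^d$ is bounded by a constant depending only on $M$. So $w(A')$ has outer measure $O(k^{1-\beta})$, and we let $k\to\infty$.
\end{proof}

\begin{lemma}\label{trapping}
\begin{enumerate}
\item[(a)] The zero set of a nonnegative subsolution is an intersection of trapping regions.
\item[(b)] If $a,b\in\cA$ and $S(a,b)>0$, there is a splitting $(L,H)$ with $a\in L$, $b\in H$ and $\min_{L\times H}S>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a subsolution $u\ge0$, put $\bar u=\sum_{n\ge0}2^{-n-1}u\circ f^n$. It has the same zeros as $u$, and $\bar u\circ f\le\bar u$. If $\bar u(f(x))=\bar u(x)$, then $u$ is constant along the orbit of $x$, so $\bar u(x)\in u(\cA)$. Therefore $\{\bar u<t\}$ is a trapping region whenever $t\notin u(\cA)$. By Lemma~\ref{sard} there are arbitrarily small such $t>0$. This proves (a).

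For (b), take $u=S(a,\cdot)$ and $t\notin u(\cA)$ with $0<t<u(b)$. Put $L=\cA\cap\{u<t\}$ and $H=\cA\cap\{u>t\}$, and use $S(x,y)\ge u(y)-u(x)$.
\end{proof}

\subsection{Balancing the fluxes}

A \emph{potential} is a continuous function $V$ with $\min V=0$ and
\begin{equation}\label{HJ}
V(y)=\min_{x\in M}\,[V(x)+c(x,y)]\qquad\text{for all }y\in M.
\end{equation}
An edge $(x,y)$ is \emph{tight} if $V(y)=V(x)+c(x,y)$. Every $y$ is the end of a backward infinite path of tight edges, whose cost is at most $V(y)$. An accumulation point $a$ of this path belongs to $\cA$ and satisfies
\[
V(y)=V(a)+S(a,y).
\]
We call any $a\in\cA$ with this property a \emph{source} of $y$.

The \emph{level} of a path $x_0,\dots,x_n$ is $V(x_0)$ plus its cost. A piece of a path has no higher level than the whole path. For a splitting $(L,H)$ we put
\[
G_V(L,H)=\min\{V(a)+S(a,b):a\in L,\ b\in H\}.
\]
This is the exponential rate of the flux from $L$ to $H$.

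\begin{definition}
A potential $V$ is \emph{balanced} if $G_V(L,H)=G_V(H,L)$ for every splitting $(L,H)$.
\end{definition}

\begin{proposition}\label{limits}
For any random perturbation of $f$, every sequence of parameters $\ep\to0$ has a subsequence along which $-\ep\log\rho_\ep$ converges uniformly to a balanced potential.
\end{proposition}

\begin{proof}
By \eqref{stationary} and condition II, $-\ep\log\rho_\ep$ differs by a uniform $o(1)$ from
\[
y\longmapsto-\ep\log\int\rho_\ep(x)\,e^{-c(x,y)/\ep}\,dm(x).
\]
These functions are uniformly bounded and equicontinuous. So along a subsequence they converge uniformly to a continuous function $V$. Laplace's method, applied to this integral and to $\int\rho_\ep\,dm=1$, shows that $V$ is a potential.

Let $(X_n)$ be the stationary chain. For fixed $n$, the density of $(X_0,\dots,X_n)$ at a path of level $\lambda$ is $\exp(-(\lambda+o(1))/\ep)$, uniformly in the path. By stationarity, for each Borel set $U$,
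\begin{equation}\label{flux}
\mathbb P(X_0\notin U,\ X_n\in U)=\mathbb P(X_0\in U,\ X_n\notin U).
\end{equation}
Suppose that $V$ is not balanced. Then for some splitting and some $\gamma>0$ we have
\[
G_V(H,L)=h\qquad\text{and}\qquad G_V(L,H)=h+6\gamma .
\]
Put $u(x)=\min_{b\in H}S(x,b)$ and $U=\{u>3\gamma\}$. The function $u$ is continuous, vanishes on $H$, and satisfies $u\circ f\ge u$.

\emph{Entering $U$.} There is a path of level less than $h+\gamma/2$ from some $b\in H$ to some $a\in L$. Then $V(a)<h+\gamma/2$, so $u(a)\ge G_V(L,H)-V(a)>5\gamma$. We can prolong the path by the orbit of $a$, at no cost and within $U$. Nearby paths also go from $M\setminus U$ to $U$. So for every fixed large $n$ the left side of \eqref{flux} is at least $\exp(-(h+\gamma/2+o(1))/\ep)$.

\emph{Leaving $U$.} Choose $\delta>0$ such that $V$, and $S$ in each variable, vary by less than $\gamma/2$ over distances less than $\delta$. If $n$ is large, every path of length $n$ and cost at most $h+\gamma$ has a point $x_k$, $0<k<n$, within $\delta$ of some $a\in\cA$. Otherwise a limit of such paths would contradict Lemma~\ref{aubry}(a).

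Suppose that a path of length $n$ and level at most $h+\gamma$ has $x_0\in U$ and $x_n\notin U$. Take $x_k$ and $a$ as above. If $a\in L$, then
\[
G_V(L,H)\le V(a)+S(a,x_n)+u(x_n)\le(h+2\gamma)+3\gamma,
\]
which is false. So $a\in H$, and
\[
V(x_0)+u(x_0)\le V(x_0)+S(x_0,a)\le h+2\gamma .
\]
This is less than $G_V(L,H)$, so $x_0$ has no source in $L$. Hence it has one in $H$. Since $u(x_0)>3\gamma$, we also get $V(x_0)<h$ and $\omega(x_0)\subset L$. But then $G_V(H,L)\le V(x_0)<h$, which is false too.

Thus the right side of \eqref{flux} is at most $\exp(-(h+\gamma+o(1))/\ep)$. For small $\ep$ this contradicts the lower bound for the left side.
\end{proof}

\begin{proposition}\label{unique}
There is only one balanced potential.
\end{proposition}

\begin{proof}
Let $V,W$ be balanced potentials and $w=W-V$. Suppose that $w$ is not constant on $\cA$. By Lemma~\ref{sard} there is $t\notin w(\cA)$ between two of its values on $\cA$. For the splitting $L=\cA\cap\{w<t\}$, $H=\cA\cap\{w>t\}$ we get
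\[
G_W(L,H)<t+G_V(L,H)=t+G_V(H,L)<G_W(H,L),
\]
a contradiction. So $w$ is constant on $\cA$. Since $V(y)=\min_{a\in\cA}[V(a)+S(a,y)]$, and likewise for $W$, the function $w$ is constant on $M$. Both potentials have minimum zero, so $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $V=V_f$ be the balanced potential of $f$. Item 1 follows from Propositions~\ref{limits} and~\ref{unique}.

Let $f_k\to f$ uniformly. Choose $\ep_k$ strictly decreasing to $0$ so fast that the standard transition density $p_k$ of $f_k$ with parameter $\ep_k$, and its stationary density $\rho_k$, satisfy
\[
\|\ep_k\log p_k+c_{f_k}\|_\infty<1/k
\qquad\text{and}\qquad
\|\ep_k\log\rho_k+V_{f_k}\|_\infty<1/k .
\]
The $p_k$ form a random perturbation of $f$. Item 1 for $f$ now gives $V_{f_k}\to V_f$ uniformly, which is item 2.

For $a\in Z_f\cap\cA$ put $Q(a)=\{y:S(a,y)=0\}\subset Z_f$. These sets cover $Z_f$, since each of its points has a source. By Lemma~\ref{trapping}(a), $Q(a)$ is an intersection of trapping regions.

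Take $y\in Q(a)$ and $b\in\omega(y)$, so that $S(y,b)=S(a,b)=0$. If $S(b,a)>0$, Lemma~\ref{trapping}(b) gives a splitting with $b\in L$, $a\in H$ and $G_V(L,H)>0$. This is impossible, because $G_V(H,L)\le V(a)+S(a,b)=0$. Hence $S(b,a)=0$ and $S(y,a)=0$. So $S$ vanishes on $Q(a)\times Q(a)$. A path of cost less than $\delta^\beta$ is a $\delta$-pseudo-orbit, so $Q(a)$ is a quasi-attractor. This proves item 3, and shows also that $Z_f\subset\cA$.
\end{proof}

\section{Generic selection}
\label{selection}

Theorem~\ref{thmB} will follow from the next statement.

\begin{proposition}\label{tie}
Let $f\in\Diff^r(M)$, $1\le r\le\infty$, and suppose that $Z_f$ is not a single quasi-attractor. Then there is a compact set $K$ not containing $Z_f$, and there are diffeomorphisms $g$ arbitrarily $C^r$ close to $f$, such that $Z_g\subset K$.
\end{proposition}

We fix such an $f$, and keep the notation $V=V_f$, $c=c_f$, $S=S_f$ and $\cA=\cA_f$. For any map $g$, the level and the \emph{defect} of an edge are measured with this same function $V$:
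\[
\Phi_g(x,y)=V(x)+c_g(x,y),\qquad\Delta_g(x,y)=\Phi_g(x,y)-V(y).
\]
Thus $V$ is a subsolution for $g$ exactly when $\Delta_g\ge0$. The words tight and source always refer to $f$ and $V$, unless stated otherwise.

\subsection{Cells of the potential}

On the open set $\{V<h\}$ consider the equivalence relation generated by identifying the points of each connected component, and identifying $x$ with $f(x)$. We call its classes the \emph{cells of level $h$}.

Cells are open. Hence the intersection of a cell of level $h$ with $\{V\le h'\}$ is compact when $h'<h$. In particular a cell contains the $\omega$-limit sets of its points. Two points of a cell are linked by finitely many arcs and applications of $f^{\pm1}$. So the cell of $x$ of level $h$ is the increasing union of its cells of levels $h'<h$.

\begin{lemma}\label{geodesic}
Let $V$ be a subsolution for a continuous map $g$, and let $J$ be a minimizing geodesic from $g(x)$ to $y$.
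\begin{enumerate}
\item[(a)] We have $V\le\Phi_g(x,y)$ on $J$.
\item[(b)] For each $\eta>0$ there is $\eta'\in\,]0,\eta]$, independent of $g,x,y$, such that $\Delta_g(x,y)\ge\eta$ implies $V\le\Phi_g(x,y)-\eta'$ on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in J$ we have, since $\beta>1$,
\[
V(z)\le V(x)+\dist(g(x),z)^\beta\le\Phi_g(x,y)-\dist(z,y)^\beta .
\]
This gives (a). Choose $\delta$ such that $V$ varies by at most $\eta/2$ over distances less than $\delta$. If $\Delta_g(x,y)\ge\eta$ and $\dist(z,y)<\delta$, then $V(z)\le\Phi_g(x,y)-\eta/2$. So (b) holds with $\eta'=\min\{\delta^\beta,\eta/2\}$.
\end{proof}

By (a) with $g=f$, a path of level less than $h$ stays in one cell of level $h$. In particular a backward tight path, together with its accumulation points, stays in any cell containing its end point.

\begin{lemma}\label{pass}
Let $(L,H)$ be a splitting. No cell of level at most $G_V(L,H)$ meets both $L$ and $H$.
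\end{lemma}

\begin{proof}
Put $G=G_V(L,H)=G_V(H,L)$, and let $V(z)<G$. If $a$ is a source of $z$ and $b\in\omega(z)$, then $V(a)+S(a,b)\le V(z)<G$. So all sources of $z$ and all points of $\omega(z)$ lie in the same part of the splitting. Call this part the side of $z$.

The points $z$ and $f(z)$ have the same side. The set of points with a source in $L$ is closed, and so is the set of points with a source in $H$. Hence the side is locally constant on $\{V<G\}$, and therefore constant on cells. Finally, each point of $\cA$ is its own source.
\end{proof}

The next lemma is the usual differentiability property of weak KAM theory. It provides the direction in which we shall perturb.

\begin{lemma}\label{direction}
For each $x\in M$ there is at most one vector $v=v(x)\in T_{f(x)}M$ such that the geodesic $\exp(tv)$, $0\le t\le1$, is minimizing and the edge $(x,\exp v)$ is tight. The domain of $v$ is compact, $v$ is continuous on it, and $v$ vanishes at the points of $\cA$ in its domain.
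\end{lemma}

\begin{proof}
Let $\exp(tv)$ be a minimizing geodesic from $z$ to $y$. Near $z$, the function $\dist(\cdot,y)^\beta$ lies below a $C^1$ function that agrees with it at $z$ and has gradient $-\beta|v|^{\beta-2}v$ there. If $v\ne0$, take $(\dist(\cdot,z')+\dist(z',y))^\beta$, with $z'\ne z$ on the geodesic and close to $z$. If $v=0$, take the function itself, whose gradient at $z$ is zero.

Choose a tight edge $(x^-,x)$. Then $V\le V(x^-)+\dist(f(x^-),\cdot)^\beta$, with equality at $x$. So some $C^1$ function $\psi$ touches $V$ from above at $x$.

Now let $v$ be as in the statement and $y=\exp v$. Then $V\ge V(y)-\dist(f(\cdot),y)^\beta$, with equality at $x$. So a $C^1$ function touches $V$ from below at $x$. Comparing differentials gives
\[
d\psi(x)=\beta|v|^{\beta-2}\langle v,Df(x)\,\cdot\,\rangle .
\]
Since $Df(x)$ is invertible and $\beta>1$, this determines $v$. If $x\in\cA$, Lemma~\ref{aubry}(b) allows $\psi=V(x)+\dist(x,\cdot)^\beta$, and then $v=0$. Finally, the graph of $v$ is compact, which gives the other assertions.
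\end{proof}

\subsection{Deepening a cell}

\noindent{\bf The cell.}
By the proof of Theorem~\ref{thmA}, there are $q,q'\in Z_f\subset\cA$ with $S(q,q')>0$. By Lemmas~\ref{trapping}(b) and~\ref{pass}, they lie in different cells at every small positive level. Fix such a level $h$ with $h\notin V(\cA)$. Let $D$ be the cell of $q$ of level $h$, and put
\[
C=\cA\cap D .
\]
Both $C$ and $\cA\setminus C$ are compact, and $\omega(x)\subset C$ for all $x\in D$. By compactness there are $h_0<h_1<h$ such that $C$ is contained in the cell of $q$ of level $h_0$. We define
\[
K=\{x\in D:V(x)\le h_0\},\qquad B=\{x\in D:h_0\le V(x)\le h_1\}.
\]
These sets are compact, and $q'\notin K$.

Since $V<h_0$ on $C$, there is $n\ge1$ with $V\circ f^n<h_0$ on $B$. Choose $\theta>0$ so small that
\begin{equation}\label{theta}
(n+2)\theta<h_1-h_0,
\end{equation}
and that every path of length $n$ starting in $B$, all of whose edges cost at most $2\theta$, ends in $\{V<h_0\}$. We say that an edge $(x,y)$ is \emph{climbing} if
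\[
x\in D,\qquad V(x)\le h_1,\qquad V(y)\ge\max\{V(x),h_0\}+\theta .
\]
The climbing edges form a compact set.

\medskip
\noindent{\bf The perturbation.}
Let $T$ be the compact set of initial points of tight climbing edges. On $T$ we have $|v|^\beta\ge\theta$, so $T\subset D\setminus\cA$ by Lemma~\ref{direction}. By continuity of $v$ there is a smooth vector field $Y$ with $\langle Y(f(x)),v(x)\rangle>0$ for $x\in T$. There is also an open set $O\supset T$, with $\ov O\subset D\setminus\cA$, such that every tight edge $(x,y)$ with $x\in\ov O$ satisfies
\[
\langle Y(f(x)),v(x)\rangle>0,\qquad c(x,y)>\theta/2,\qquad V(y)>h_0+\theta/2 .
\]
Take a smooth function $\chi:M\to[0,1]$, supported in $f(O)$ and equal to $1$ near $f(T)$. Let $\varphi_s$ be the flow of $-\chi Y$, and put
\[
g_s=\varphi_s\circ f .
\]
Then $g_s=f$ outside $O$, and $g_s\to f$ in $\Diff^r(M)$ when $s\to0$.

Edges whose defects tend to zero accumulate on tight edges, and limits of minimizing geodesics are minimizing. So by compactness there are $\eta\in\,]0,\theta/2[$ and $\tau>0$ with the following properties.
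\begin{enumerate}
\item[(P1)] Let $x\in\ov O$ and $\Delta_f(x,y)\le2\eta$. Then $c(x,y)>\theta/2$ and $V(y)>h_0+\theta/2$. If moreover $\dist(z,f(x))\le\tau$, then $z\ne y$, and the unit initial vector $e$ of any minimizing geodesic from $z$ to $y$ satisfies $\langle Y(z),e\rangle\ge\tau$.
\item[(P2)] If $(x,y)$ is climbing and $\Delta_f(x,y)\le2\eta$, then $x\in O$ and $\chi=1$ on the closed $\tau$-ball around $f(x)$.
\end{enumerate}
Let $\eta'$ be given by Lemma~\ref{geodesic}(b) for this $\eta$. We take any $s>0$ so small that, for all $\sigma\in[0,s]$,
\begin{equation}\label{small}
\dist(g_\sigma,f)\le\tau,\qquad|c_{g_\sigma}-c|\le\eta,\qquad|V\circ g_\sigma-V\circ f|\le\eta'/2,
\end{equation}
and that $\kappa=(\tau s)^\beta$ is at most $\eta'$. We write $g=g_s$.

\begin{lemma}\label{effect}
If $s$ is small enough, then:
\begin{enumerate}
\item[(a)] $V$ is a subsolution for $g$, and every cell containing $x$ contains $g(x)$;
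\item[(b)] $c_g\ge c+\kappa$ on the climbing edges with $\Delta_f\le2\eta$;
\item[(c)] $\cA_g=\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x,y)$ be as in (P1). The function $\sigma\mapsto\dist(g_\sigma(x),y)$ is Lipschitz. By the first variation formula, its derivative is at least $\tau\chi(g_\sigma(x))$ wherever it exists. So $c_{g_\sigma}(x,y)\ge c(x,y)$. For the edges in (P2) the distance increases by at least $\tau s$, which gives (b).

Edges starting outside $O$ keep their cost. The remaining edges have $\Delta_f>2\eta$, hence $\Delta_{g_\sigma}>\eta$. So $V$ is a subsolution for every $g_\sigma$, $0\le\sigma\le s$. In particular the arc $\sigma\mapsto g_\sigma(x)$, which joins $f(x)$ to $g(x)$, lies in $\{V\le V(x)\}$. This proves (a).

Since $\ov O\cap\cA=\emptyset$, there is $\alpha>0$ such that $S(x,x')\ge\alpha$ for all sufficiently close $x,x'\in\ov O$. By the pigeonhole principle there is $N$ such that every path with $N$ visits to $\ov O$ has $f$-cost at least $\alpha$. For small $s$ we have $N\|c_g-c\|_\infty\le\alpha/2$. Then a path with exactly $N$ visits, and hence any path with at least $N$ visits, costs at least $\alpha/2$ for both maps.

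Running a closed path $N$ times, we see that every closed path meeting $\ov O$ costs at least $\alpha/(2N)$ for both maps. The other closed paths have the same cost for $f$ and for $g$. This proves (c).
\end{proof}

\subsection{Comparing the fluxes}

In the next two lemmas $(L,H)$ is an arbitrary splitting and
\[
G=G_V(L,H)=G_V(H,L)
\]
is computed for $f$. The map $g$ and the constant $\kappa$ do not depend on the splitting.

\begin{lemma}\label{lower}
For all $b\in H$ and $a\in L$ we have $V(b)+S_g(b,a)\ge G$. If $b\in C$ and $a\notin C$, then $V(b)+S_g(b,a)\ge G+\kappa$.
\end{lemma}

\begin{proof}
Take a path $b=x_0,\dots,x_k=a$, with edges $e_i=(x_i,x_{i+1})$. Let $\lambda$ be $V(b)$ plus its $g$-cost. Summing the definition of the defects gives
\begin{equation}\label{telescope}
\Phi_g(e_i)\le\lambda-\sum_{j<i}\Delta_g(e_j).
\end{equation}
By Lemmas~\ref{geodesic}(a) and~\ref{effect}(a), the ends of $e_i$ lie in a common cell at every level above $\Phi_g(e_i)$. So $a$ and $b$ lie in a common cell at every level above $\lambda$. Lemma~\ref{pass} gives $\lambda\ge G$.

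Now let $b\in C$ and $a\notin C$. The path leaves $D$, so there is a first index $i$ with $\Phi_g(e_i)>h_1$. The points $x_0,\dots,x_i$ lie in $D\cap\{V\le h_1\}$. We claim that for some $j\le i$,
\begin{equation}\label{penalty}
\Delta_g(e_j)\ge\eta\qquad\text{or}\qquad c_g(e_j)\ge c(e_j)+\kappa .
\end{equation}

Suppose not. Then $\Delta_f(e_j)<2\eta$ for all $j\le i$, by \eqref{small}. By Lemma~\ref{effect}(b), none of these edges is climbing. Let $l\le i$ be the last index with $V(x_l)<h_0$. Then $V(x_{l+1})<h_0+\theta$. For $l<j\le i$ we have $x_j\in B$ and $V(x_{j+1})<V(x_j)+\theta$, so $c(e_j)<\theta+2\eta<2\theta$. The choice of $\theta$ and of $l$ forces $i-l\le n$. Hence
\[
h_1-\eta<\Phi_g(e_i)-\Delta_g(e_i)=V(x_{i+1})<h_0+(n+1)\theta .
\]
This contradicts \eqref{theta}, and the claim is proved.

Put $\lambda'=\max\{h_1,\lambda-\kappa\}$. We check that the ends of each edge lie in a common cell at every level above $\lambda'$. The edges before $e_i$ have $\Phi_g\le h_1$. Either alternative in \eqref{penalty} gives $\Delta_g(e_j)\ge\kappa$, so by \eqref{telescope} the edges after $e_j$ have $\Phi_g\le\lambda-\kappa$.

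This leaves only $e_i$, in the case $j=i$. Under the first alternative, Lemma~\ref{geodesic}(b) joins $g(x_i)$ to $x_{i+1}$ within $\{V\le\lambda-\kappa\}$, while $V(x_i)\le h_1$. Under the second, $\Phi_f(e_i)\le\lambda-\kappa$, and we apply Lemma~\ref{geodesic}(a) to $f$.

So $a$ and $b$ lie in a common cell at every level above $\lambda'$. Since $b\in D$ and $a\notin D$, we get $\lambda'\ge h>h_1$, that is, $\lambda'=\lambda-\kappa$. Lemma~\ref{pass} now gives $\lambda-\kappa\ge G$.
\end{proof}

\begin{lemma}\label{upper}
If $C$ meets $H$, then
\[
\min\{V(a)+S_g(a,b):a\in L,\ b\in H\}\le G .
\]
\end{lemma}

\begin{proof}
Let $L^*$ be the union of $L$ and the cells of level $G$ that meet $L$. Define $H^*$ in the same way. These sets are disjoint by Lemma~\ref{pass}. They cover $\{V<G\}$, because every cell meets $\cA$. We first show that
\begin{equation}\label{avoid}
\text{no edge has }\ x\in O\cap L^*,\quad\Delta_f(x,y)\le2\eta,\quad V(y)\le G+\theta/2 .
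\end{equation}
For such an edge, (P1) would give $G>h_0$. Then $C$ lies in one cell of level $G$, and so $C\subset H^*$. But $x\notin\cA$, so $x$ lies in a cell contained in $L^*$. That cell contains $\omega(x)\subset C$, a contradiction.

Let $z\in L^*\setminus L$. A backward tight path ending at $z$ stays in the cell of $z$ and accumulates on $L$. By \eqref{avoid} none of its edges starts in $O$, so it has the same cost for $g$ as for $f$. Therefore
\begin{equation}\label{start}
\min_{a\in L}\,[V(a)+S_g(a,z)]\le V(z)\qquad\text{for all }z\in L^*.
\end{equation}
For $z\in L$ this holds because $\cA_g=\cA$. Similarly, the $g$-orbit of a point $z\in H^*\setminus H$ stays in a compact part of the cell of $z$ and accumulates on $\cA_g=\cA$. Hence
\begin{equation}\label{end}
\min_{b\in H}S_g(z,b)=0\qquad\text{for all }z\in H^*.
\end{equation}

Fix $0<\gamma<\eta'/2$. By the definition of $G$, there are paths from $L^*$ to $H^*$ whose level for $f$ is at most $G+\gamma$. Let $x_0,\dots,x_k$ be one of minimal length. Its inner points are in neither $L^*$ nor $H^*$, so they satisfy $V\ge G$. It follows that every edge but the first has $c\le\gamma$, and every edge but the last has $\Delta_f\le\gamma$.

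If no edge starts in $O$, the path has the same cost for $g$. Suppose that an edge $(x_j,x_{j+1})$ starts in $O$. If it had $\Delta_f\le2\eta$, it would cost more than $\theta/2>\gamma$ by (P1). It would then be the first edge, contrary to \eqref{avoid}. So it has $\Delta_f>2\eta>\gamma$, and it is the last edge.

By Lemma~\ref{geodesic}(b), a geodesic joins $f(x_{k-1})$ to $x_k$ within $\{V\le G+\gamma-\eta'\}$. By \eqref{small}, the arc $\sigma\mapsto g_\sigma(x_{k-1})$ then lies in $\{V<G\}$. So $g(x_{k-1})$ is in the same cell of level $G$ as $x_k$, and hence in $H^*$. We replace $x_k$ by $g(x_{k-1})$, which makes the last edge free for $g$.

In both cases we have a path from $L^*$ to $H^*$ such that $V(x_0)$ plus its $g$-cost is at most $G+\gamma$. We combine it with \eqref{start} and \eqref{end}, and let $\gamma\to0$.
\end{proof}

\subsection{Concentration on a single quasi-attractor}

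\begin{proof}[Proof of Proposition~\ref{tie}]
Let $W=V_g$, and let $w$ be the restriction of $W-V$ to $\cA$. Since $\cA_g=\cA$, Lemma~\ref{aubry}(b) applies to both potentials on $\cA$. So $w(\cA)$ has zero measure by Lemma~\ref{sard}. For a splitting $(L,H)$ we write $G=G_V(L,H)$ as before, and
\[
G'(L,H)=\min\{W(a)+S_g(a,b):a\in L,\ b\in H\}.
\]
Since $W$ is the balanced potential of $g$, we have $G'(L,H)=G'(H,L)$.

First we show that $w$ is constant on $C$. Otherwise choose $t\notin w(\cA)$ between two values of $w$ on $C$, and put $L=\{w<t\}$ and $H=\{w>t\}$. Then $C$ meets $H$, and Lemmas~\ref{upper} and~\ref{lower} give the contradiction
\[
G'(L,H)<t+G<G'(H,L).
\]

Next we show that $w\ge w(q)+\kappa$ on $\cA\setminus C$. Otherwise there is $t\notin w(\cA)$ with $t<w(q)+\kappa$ such that $L=\{w<t\}\setminus C$ is nonempty. With $H=\cA\setminus L\supset C$ we obtain a splitting. Lemma~\ref{upper} gives $G'(L,H)<t+G$. On the other hand, for $a\in L$ Lemma~\ref{lower} gives
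\[
W(b)+S_g(b,a)\ge
\begin{cases}
w(b)+G&\text{if }b\in H\setminus C,\\
w(q)+G+\kappa&\text{if }b\in C.
\end{cases}
\]
Both bounds exceed $t+G$. So $G'(H,L)>t+G$, again a contradiction.

Since $V(q)=0$, we have $w(q)=W(q)\ge0$. Thus $W=V+w\ge\kappa$ on $\cA\setminus C$. We showed in the proof of Theorem~\ref{thmA} that $Z_g\subset\cA_g$. Therefore $Z_g\subset C\subset K$. The set $K$ does not depend on $s$ and misses $q'\in Z_f$, and $s$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By item 2 of Theorem~\ref{thmA}, the compact set $Z_f$ depends upper semicontinuously on $f\in\Diff^r(M)$. An upper semicontinuous map from a Baire space to the nonempty compact subsets of a compact metric space is continuous, for the Hausdorff distance, at a residual set of points~\cite{Fo}.

Let $f$ be such a point. If $Z_f$ were not a single quasi-attractor, Proposition~\ref{tie} would give maps $g\to f$ with $Z_g\subset K$, where $K$ is compact and $Z_f\not\subset K$. This contradicts continuity at $f$. So $Z_f$ is a quasi-attractor $Q_f$.

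Finally let $U$ be a neighborhood of $Q_f$, and choose $\gamma>0$ with $V_f\ge3\gamma$ outside $U$. By item 2 of Theorem~\ref{thmA}, $V_g\ge2\gamma$ outside $U$ for all $g$ uniformly close to $f$. By item 1, the stationary densities of any random perturbation of $g$ are at most $e^{-\gamma/\ep}$ outside $U$ for small $\ep$. Integrating gives the stated estimate.
\end{proof}

\end{document}
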